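\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sO}{\mathcal O}
\newcommand{\sS}{\mathcal S}
\newcommand{\sI}{\mathcal I}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sF}{\mathcal F}
\newcommand{\sL}{\mathcal L}
\newcommand{\sN}{\mathcal N}
\newcommand{\fE}{\mathfrak E}
\newcommand{\G}{\mathbb G}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\an}{\mathrm{an}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\wB}{\widehat B}
\newcommand{\wO}{\widehat\Omega}
\newcommand{\wU}{\widetilde U}
\newcommand{\wrho}{\widetilde\rho}
\newcommand{\oX}{\overline X}
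\newcommand{\oE}{\overline E}
\newcommand{\x}{\xrightarrow}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}

\title[Special $L$-values over arithmetic schemes]{Special $L$-values of Anderson modules and shtukas over arithmetic schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a class number formula for Anderson $A$-modules over base schemes of any dimension, with no regularity or flatness assumption. We deduce it from a formula for the $\infty$-adic $L$-series of shtukas. The latter applies to all $A$-motives, effective or not and of any weights, and gives the leading coefficient at $1$.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\noindent Fix a finite field $k$ with $q$ elements, a smooth projective geometrically connected curve over $k$, and a closed point $\infty$ on it. We write $A$ for the ring of functions regular outside $\infty$, $K$ for its fraction field, $K_\infty$ for the completion of $K$ at $\infty$, and $\mathfrak m_\infty$ for the maximal ideal of the valuation ring of $K_\infty$. Unlabelled products are over $k$. The Fitting ideal of a finite $A$-module $M$ is denoted by $|M|$. For $A=k[t]$ we identify it with its monic generator. The letter $R$ stands for the integral closure of $A$ in a finite extension of $K$.

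By an \emph{arithmetic scheme} we mean any separated scheme $X$ of finite type over $A$. It may be singular, non-reduced or not flat over $A$. Let $X_0$ be its set of closed points. For $x\in X_0$ let $k_x$ be the residue field and $\deg x=[k_x:k]$. When $A=k[t]$, the Goss zeta values of $X$ are
$$\zeta(X,n)=\prod_{x\in X_0}\big(1-|k_x|^{-n}\big)^{-1}\qquad(n\geq1).$$
For $X=\Spec R$, the formulas of Taelman \cite{T} and Fang \cite{F} express them through a lattice of units and a class module. We look for such an expression for every $X$.

\begin{defn}
An \emph{additive group} over a $k$-scheme is a $k$-vector space scheme which is Zariski locally isomorphic to $\G_a^d$. An \emph{Anderson module} over $X$ is an additive group $E$ over $X$ with a $k$-algebra homomorphism $\varphi:A\to{\rm End}_k(E)$ such that $\partial\varphi_a-a$ is nilpotent on $\Lie(E)$ for all $a\in A$. We let $A$ act on $\Lie(E)$ through $\partial\varphi$.
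\end{defn}

\begin{lem}\label{euler}
For each $x\in X_0$ there is a unique $f_x\in K\cap(1+\mathfrak m_\infty)$ with $|E(k_x)|=f_x\cdot|\Lie(E)(k_x)|$. The product
$$L(E/X)=\prod_{x\in X_0}f_x^{-1}$$
converges in $1+\mathfrak m_\infty$.
\end{lem}

This is proved in section 4. The $n$-th tensor power of the Carlitz module gives $L(C^{\otimes n}/X)=\zeta(X,n)$.

Suppose that $X$ is proper over $A$. Let $X^\an$ be the rigid analytic space attached to $X\otimes_AK_\infty$. The exponential is a morphism $\exp_E:\Lie(E)\to E$ of sheaves of $A$-modules on $X^\an$.

\begin{defn}
The \emph{complex of units} of $E$ is
$$U(E/X)=\Cone\Big(R\Gamma(X,E)\oplus R\Gamma(X^\an,\Lie(E))\x{(x,\xi)\mapsto x-\exp_E\xi}R\Gamma(X^\an,E)\Big)[-1],$$
where $X$ has the Zariski topology. Put $V=R\Gamma(X,\Lie(E))$, so that $R\Gamma(X^\an,\Lie(E))=V\otimes_AK_\infty$. The projection to $\xi$ induces the \emph{regulator}
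$$\rho:U(E/X)\otimes_AK_\infty\to V\otimes_AK_\infty.$$
We write $U^m$ and $V^m$ for the cohomology modules of $U(E/X)$ and $V$.
\end{defn}

Let $M_1$ and $M_2$ be finitely generated $A$-modules with a given isomorphism $M_1\otimes_AK_\infty\simeq M_2\otimes_AK_\infty$. We denote by $[M_1:M_2]$ the invertible $A$-submodule of $K_\infty$ such that $\det(M_2/\tors)=[M_1:M_2]\cdot\det(M_1/\tors)$.

\begin{thm}\label{main}
Let $X$ be a proper $A$-scheme and let $E$ be an Anderson module over $X$. Then the $A$-modules $U^m$ are finitely generated and almost all zero, the regulator induces isomorphisms $U^m\otimes_AK_\infty\simeq V^m\otimes_AK_\infty$, and
\begin{equation}\label{formula}
L(E/X)\cdot A=\prod_m\Big([V^m:U^m]\cdot\frac{|V^m_\tors|}{|U^m_\tors|}\Big)^{(-1)^m}.
\end{equation}
\end{thm}

Since $A^\times=k^\times$, this equality determines the element $L(E/X)$ of $1+\mathfrak m_\infty$.

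\begin{rem}
For $X=\Spec R$, the only nonzero $U^m$ are $U^0=\exp_E^{-1}(E(R))$ and the class module $U^1$. Then (\ref{formula}) reads $L(E/R)\cdot A=[\Lie(E)(R):U^0]\cdot|U^1|$, and this case is known. For $A=k[t]$ it is due to Taelman \cite{T} for Drinfeld modules and to Fang \cite{F} for $t$-modules; see also \cite{D}. For general $A$ it was proved by Mornev \cite{M} for Drinfeld modules with good reduction everywhere, and by Angl\`es, Ngo Dac and Tavares Ribeiro \cite{ANT} for admissible Anderson modules. Caruso, Gazda and Lucas \cite{CGL} removed the admissibility assumption. Their formula has a variable and covers what they call effective Anderson motives over $R$. Equivariant refinements, which we do not consider, are given in \cite{FGHP,FMM}. In all these works the base has dimension one. Theorem \ref{main} is a function field counterpart of the conjectures on zeta values of proper schemes over $\mathbb Z$ in \cite{FM}.
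\end{rem}

\begin{exa}\label{legendre}
Let $q=p$ be odd and $A=k[t]$. Let $X\subset\mathbb P^2_A$ be the Legendre surface $y^2=x(x-1)(x-t)$. Its Hasse invariant $b\in A$ is the coefficient of $x^{p-1}$ in $(x(x-1)(x-t))^{(p-1)/2}$. Put $\ell_s=\prod_{r=1}^s(t-t^{q^r})$. Then $U^0$ and $U^1$ are both free of rank one, and
$$\zeta(X,1)=\Big(\sum_{s\geq0}\frac1{\ell_s}\Big)\Big/\Big(\sum_{s\geq0}\frac{b^{(q^s-1)/(q-1)}}{\ell_s}\Big).$$
\end{exa}

Anderson modules do not account for $\zeta(X,n)$ with $n\leq0$, nor for $L$-values of motives such as $M\otimes M^\vee$. We therefore pass to shtukas. For a $k$-scheme $Y$ we regard coherent sheaves on $Y\times\Spec A$ as $\sO_Y\otimes A$-modules on $Y$. A map $\sigma$ between two of them is \emph{$q^s$-linear} if it is $A$-linear and $\sigma(fy)=f^{q^s}\sigma(y)$ for $f\in\sO_Y$. The same conventions apply with $K$ in place of $A$. Let $\Gamma\subset X\times\Spec A$ be the graph of the structure morphism.

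\begin{defn}
A \emph{shtuka} $\sS=(P,Q,j)$ on $X$ consists of coherent $\sO_X\otimes A$-modules $P\subset Q$ and a $q$-linear map $j:P\to Q$, such that $\Lie(\sS)=Q/P$ is killed by a power of the ideal of $\Gamma$. For $x\in X_0$ put $P_x=(P\otimes_{\sO_X}k_x)\otimes_AK$, and define $Q_x$ likewise. The inclusion $i:P\to Q$ induces an isomorphism $i_x:P_x\to Q_x$. We set
$$f_x(z)={\det}_K(1-z\,i_x^{-1}j_x\mid P_x),\qquad L(\sS,z)=\prod_{x\in X_0}f_x(z)^{-1}\in1+zK[[z]].$$
\end{defn}

The product makes sense because $f_x(z)\equiv1\bmod z^{\deg x}$ (Lemma \ref{trace}). Let $M$ be a locally free $\sO_X\otimes A$-module of finite rank with a $q$-linear map $\tau_M:M\to M[1/\Gamma]$. This includes every $A$-motive over $X$, and every locally free integral model of an $A$-motive with bad reduction. Take $P=M$ and $j=\tau_M$, and let $Q$ be generated by $M$ and $\tau_M(M)$. We obtain a shtuka whose $L$-series is that of $M$. For $A=k[t]$, the Carlitz twists give $\prod_x(1-z^{\deg x}|k_x|^{-n})^{-1}$ for every $n\in\mathbb Z$.

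\begin{defn}
Let $X$ be proper over $A$. Let $\sS_z$ be the complex $P[z]\x{1-zj}Q[z]$ in degrees $-1$ and $0$. Let $\sS_z^\an$ be the complex on $X^\an$ whose sections over an affinoid $\Sp\wB$ are obtained from $\sS_z$ by extending scalars to $\wB\,\widehat\otimes\,A[z]$, where $A[z]$ has the trivial norm. Put
$$\wU=\Cone\big(R\Gamma(X,\sS_z)\to R\Gamma(X^\an,\sS_z^\an)\big)[-1],\qquad V=R\Gamma(X,\Lie(\sS)).$$
The \emph{complex of units} $U(\sS)$ is the derived specialization of $\wU$ at $z=1$.
\end{defn}

Let $T=K_\infty\langle z\rangle$ be the Tate algebra. In section 2 we show that the series $\sum_s(zji^{-1})^s$, taken modulo $P$, defines a regulator
$$\wrho:\wU\otimes_{A[z]}T\to V\otimes_AT.$$
Let $\rho$ be its specialization at $z=1$. Determinants of perfect complexes are those of \cite{KM}.

\begin{thm}\label{shtuka}
Let $\sS$ be a shtuka on a proper $A$-scheme $X$.

(1) The complex $\wU$ is perfect over $A[z]$ and specializes to $V$ at $z=0$. There is a unique isomorphism $\gamma:(\det_AV)[z]\simeq\det_{A[z]}\wU$ which is the identity at $z=0$.

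(2) The regulator $\wrho$ becomes a quasi-isomorphism over the local ring $T_{(z)}$, and $\det(\wrho)\circ\gamma$ is multiplication by $L(\sS,z)$. In particular $L(\sS,z)$ lies in the fraction field of $T$.

(3) Let $e$ be the order of $L(\sS,z)$ at $z=1$, and let $L^*(\sS)$ be the value of $(1-z)^{-e}L(\sS,z)$ at $z=1$. Then
$$e=\sum_m(-1)^m\,{\rm length}\,H^m(\Cone\wrho)_{(z-1)}.$$
The map $(1-z)^{-e}\det(\wrho)$ specializes at $z=1$ to an isomorphism $\rho^*$ of $K_\infty$-lines, and
$$\rho^*\big({\det}_AU(\sS)\big)=L^*(\sS)\cdot{\det}_AV.$$
If $\rho$ is a quasi-isomorphism, then $e=0$, $\rho^*=\det\rho$, and $L(\sS,1)\cdot A$ is the right side of (\ref{formula}) with $U^m=H^m(U(\sS))$.
\end{thm}

Over a ring of integers this gives a class number formula for all $A$-motives.

\begin{cor}\label{curve}
Let $X=\Spec R$ and let $Q$ be torsion free over $R\otimes A$. Then $L(\sS,z)\in T$, and $U^m=0$ for $m\neq0,1$. We have $L(\sS,1)\neq0$ if and only if $U^1$ is finite and $\rho:U^0\otimes_AK_\infty\to V^0\otimes_AK_\infty$ is bijective. In that case
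$$L(\sS,1)\cdot A=[V^0:U^0]\cdot|U^1|\cdot|V^0_\tors|\cdot|U^0_\tors|^{-1}.$$
\end{cor}

\begin{rem}
The use of determinants of shtuka cohomology for special values goes back to V.~Lafforgue \cite{L}, and was developed on curves in \cite{F,M}. Our complex $U(\sS)$ is modelled on Gazda's motivic cohomology and class module \cite{G1}, which are computed for Carlitz twists in \cite{GM}. The variable $z$ is the deformation of \cite{ATR}. Noneffective motives are mentioned in \cite{CGL} as a possible further setting for the class formula. The variable cannot be dropped from the description of $e$. For instance, take $A=k[t]$, $X=\Spec A/(t)$, $P=Q=A^m$, and let $j$ be a unipotent Jordan block. Then $e=-m$, whereas the cohomology of $U(\sS)$ does not depend on $m$.
\end{rem}

Properness is no restriction on the $L$-values that are covered.

\begin{thm}\label{open}
Let $X$ be any arithmetic scheme. Every Anderson module $E$ (resp. shtuka $\sS$) on $X$ extends to an Anderson module $E'$ (resp. shtuka $\sS'$) on a proper $A$-scheme $X'$ containing $X$ as an open subscheme, in such a way that all Euler factors outside $X$ equal $1$. Thus $L(E/X)=L(E'/X')$ and $L(\sS,z)=L(\sS',z)$ are given by Theorems \ref{main} and \ref{shtuka}.
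\end{thm}

In section 2 we construct models of a shtuka and its regulator. In section 3 we prove Theorem \ref{shtuka}. The point is that modulo $z^n$ the regulator is induced by two explicit operators on coherent sheaves, to which the trace formula of B\"ockle and Pink applies. In section 4 we attach a shtuka to each Anderson module and prove Theorem \ref{main}. Section 5 contains the proof of Theorem \ref{open}.

\section{Models of shtukas and the regulator}

\noindent Let $\sS=(P,Q,j)$ be a shtuka on a proper $A$-scheme $X$. Fix a nonconstant $t\in A$, and let $\theta$ be its image in $\sO_X$. The letter $t$ will always refer to the action of the coefficient ring. After replacing $t$ by $t^{q^m}$ with $m$ large, we may assume that
$$(t-\theta)Q\subset P.$$
Then $\Lie(\sS)$ is a coherent $\sO_X$-module. The formula $j'(y)=j((t-\theta)y)$ defines a $q$-linear endomorphism of $Q$. We have $j'(p)=(t-\theta^q)j(p)$ for $p\in P$, and hence
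\begin{equation}\label{rel}
j'^s(p)=(t-\theta^{q^s})\,j'^{s-1}(jp)\qquad(p\in P,\ s\geq1).
\end{equation}

The morphism $\theta:X\to\mathbb A^1$ is proper. A \emph{compactification} of $X$ is a proper $\mathbb P^1$-scheme $\oX$ whose restriction to $\mathbb A^1$ is $X$ and whose fibre $D$ at infinity is an effective Cartier divisor. One exists by Nagata's theorem. Let $\iota:X\to\oX$ be the inclusion and let $\sI$ be the ideal of $D$. Near $D$ it is generated by $u=1/\theta$.

A \emph{chart} is an affine open $W=\Spec B^\circ$ of $\oX$ which either misses $D$ or lies over $\Spec k[u]$. We write $W\cap X=\Spec B$. Let $\wB^\circ$ be the $\sI$-adic completion of $B^\circ$ and let $\wB=\wB^\circ[1/u]$. Both rings are zero if $W$ misses $D$. Fix a finite covering of $\oX$ by charts, and denote its \v Cech complexes by $\check C$. Intersections of charts are charts. The $W\cap X$ form an affine covering of $X$. Since $\oX$ is proper, the $\Sp\wB$ form an admissible affinoid covering of $X^\an$. By the acyclicity of coherent sheaves on affine schemes and on affinoids, these \v Cech complexes compute all the cohomology that occurs below.

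\begin{defn}
A \emph{model} of $\sS$ on $\oX$ is a coherent $\sO_{\oX}\otimes A$-submodule $Q^\circ\subset\iota_*Q$ which restricts to $Q$ and satisfies $j'(Q^\circ)\subset\sI Q^\circ$. We put $P^\circ=Q^\circ\cap\iota_*P$.
\end{defn}

\begin{lem}\label{model}
(1) Models exist. If $Q^\circ$ is a model, so is $\sI^NQ^\circ$ for $N\geq0$, and $\sI^NQ^\circ\cap\iota_*P=\sI^NP^\circ$.

(2) For a model, $Q^\circ/P^\circ=\iota_*\Lie(\sS)$ and $j(P^\circ)\subset\sI Q^\circ$.

(3) For all $m\geq0$, the map $1-zj:(P^\circ/\sI^mP^\circ)[z]\to(Q^\circ/\sI^mQ^\circ)[z]$ is bijective. The same holds at $z=1$.

(4) There is a natural quasi-isomorphism
$$\wU\simeq R\Gamma\big(\oX,\;P^\circ[z]\x{1-zj}Q^\circ[z]\big).$$
\end{lem}

\begin{proof}
(1) Let $Q^\circ\subset\iota_*Q$ be any coherent extension of $Q$. Then $j'(Q^\circ)\subset\sI^{-c}Q^\circ$ for some $c$, so $j'(\sI^NQ^\circ)\subset\sI^{qN-c}Q^\circ$. Hence $\sI^NQ^\circ$ is a model when $(q-1)N>c$. For a model we can take $c=-1$. The last assertion holds because $u$ is bijective on $\iota_*P$.

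(2) We work on a chart meeting $D$. The element $ut-1$ kills $Q^\circ/P^\circ$, so $u$ is bijective on this module. It therefore equals its localization $\iota_*\Lie(\sS)$. For $p\in P^\circ$, (\ref{rel}) gives $(u^qt-1)j(p)=u^qj'(p)\in uQ^\circ$. But $u^qt-1$ is bijective on the $u$-power torsion module $\iota_*Q/uQ^\circ$. Hence $j(p)\in uQ^\circ$.

(3) As $u$ is bijective on $Q^\circ/P^\circ$, the inclusion $P^\circ\subset Q^\circ$ is bijective on the graded pieces of the $u$-adic filtrations. By (2), $j(u^mP^\circ)\subset u^{m+1}Q^\circ$. So $1-zj$ induces the same map on the graded pieces as the inclusion.

(4) On a chart meeting $D$, the module $M=Q^\circ(W)[z]$ has no $u$-torsion. Its $u$-adic completion $\widehat M$ therefore fits into an exact sequence
$$0\to M\to M[1/u]\oplus\widehat M\to\widehat M[1/u]\to0,$$
and the same is true for $P^\circ$. The terms $M[1/u]$ form $\sS_z(B)$, and the terms $\widehat M[1/u]$ form $\sS_z^\an(\wB)$. The terms $\widehat M$ form an acyclic complex by (3). On a chart missing $D$, the completed terms are zero and $M=Q(B)[z]$. The claim follows on taking \v Cech complexes.
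\end{proof}

Put $\Lie(\wB)=\Lie(\sS)(B)\otimes_B\wB$. This is a Banach space over $k((u))$ on which $t$ acts as $1/u$. As $K_\infty=A\otimes_{k[t]}k((1/t))$, it is a $K_\infty$-vector space, and $\Lie(\wB)\langle z\rangle$ is a $T$-module. Apply the theorem on formal functions \cite[4.1.7]{EGA} to a coherent extension of $\Lie(\sS)$ on $\oX\times\Spec k[z]$, and invert $u$. This shows that the natural map
\begin{equation}\label{gaga}
V\otimes_AT\to\check C\big(\Lie(\wB)\langle z\rangle\big)
\end{equation}
is a quasi-isomorphism. Let $\ell_s=\prod_{r=1}^s(t-t^{q^r})\in A$, and write $[y]$ for the class in $\Lie(\wB)$ of $y\in Q(B)$.

\begin{lem}\label{lambda}
For $y\in Q^\circ(W)$, the series
$$\lambda(y)=\sum_{s\geq0}z^s\,\ell_s^{-1}\,[j'^sy]$$
lies in $\Lie(\wB)\langle z\rangle$. The resulting $A[z]$-linear map $\lambda$ on $Q^\circ(W)[z]$ vanishes on $(1-zj)P^\circ(W)[z]$.
\end{lem}

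\begin{proof}
We may assume that $W$ meets $D$. Choose finitely many generators $y_a$ of $Q^\circ(W)$ over $B^\circ[t]$. Write $j'y_a=u\sum_bc_{ab}y_b$, with $c_{ab}\in B^\circ[t]$ of degree at most $r$ in $t$. Suppose that $y$ is a combination of the $y_a$ with coefficients of degree at most $r_0$. By induction, $j'^sy$ is $u^{(q^s-1)/(q-1)}$ times such a combination with coefficients of degree at most $r_0+rs$. Thus
$$[j'^sy]\in u^{(q^s-1)/(q-1)-r_0-rs}\sum_a\wB^\circ[y_a].$$
Since $\ell_s^{-1}$ acts as an element of $k[[u]]$, the coefficients of $\lambda(y)$ tend to $0$.

For $p\in P^\circ(W)$ we have $[p]=0$. By (\ref{rel}), $\ell_s^{-1}[j'^sp]=\ell_{s-1}^{-1}[j'^{s-1}jp]$ for $s\geq1$. So $\lambda(p)=z\lambda(jp)$.
\end{proof}

Formally $ji^{-1}=(t-\theta^q)^{-1}j'$, so $\lambda$ is the series $\sum_s(zji^{-1})^s$ modulo $P$.

\begin{defn}
By Lemma \ref{model} (4) and (\ref{gaga}), $\lambda$ induces a morphism $\wU\to V\otimes_AT$. The regulator $\wrho$ is its $T$-linear extension.
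\end{defn}

The regulator does not depend on $\oX$ or on the model. Indeed, two compactifications are dominated by a third one. On it, the pullbacks of two given models generate a model. The comparison maps are compatible with Lemma \ref{model} (4) and with the formula for $\lambda$.

\section{Proof of Theorem \ref{shtuka}}

\noindent We need the trace formula in the following form.

\begin{lem}\label{trace}
Let $Y$ be a proper $k$-scheme and let $\sF$ be a coherent $\sO_Y\otimes K$-module. For $1\leq s\leq r$ let $\sigma_s$ be a $q^s$-linear endomorphism of $\sF$, and put $g=1-\sum_sz^s\sigma_s$. For a closed point $y$ put $\sF_y=\sF\otimes_{\sO_Y}k_y$. Then $\det_K(g\mid\sF_y)\equiv1\bmod z^{\deg y}$, and
$$\prod_m{\det}_K\big(g\mid H^m(Y,\sF)\big)^{(-1)^m}=\prod_y{\det}_K(g\mid\sF_y)\quad\text{in }1+zK[[z]].$$
\end{lem}

\begin{proof}
Let $r=1$. Over an algebraic closure of $K$, the space $\sF_y$ is a sum of $\deg y$ eigenspaces for $k_y$, which $\sigma_1$ permutes cyclically. This gives the congruence. The equality is the trace formula of B\"ockle and Pink \cite[Theorem 9.6.5]{BP} for $Y\to\Spec k$ with coefficients in the field $K$.

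For general $r$ we use a companion matrix, as in \cite[section 2]{F}. Let $\sF_s$ be the pullback of $\sF$ by the $s$-th power of the $q$-Frobenius of $Y$. Let $c:\sF_s\to\sF_{s+1}$ be the canonical $q$-linear map. Then $\sigma_s=\sigma_s'c^{s-1}$ for a $q$-linear map $\sigma'_s:\sF_{s-1}\to\sF$. On $\sF_0\oplus\dots\oplus\sF_{r-1}$ define
$$\sigma(y_0,\dots,y_{r-1})=\Big(\sum_s\sigma'_sy_{s-1},\;cy_0,\dots,cy_{r-2}\Big).$$
Block elimination shows that $1-z\sigma$ and $g$ have the same determinant on each cohomology group and on each fibre. So we are reduced to $r=1$.
\end{proof}

Choose a model, and put $\bP=R\Gamma(\oX,P^\circ)$ and $\bQ=R\Gamma(\oX,Q^\circ)$. These are perfect complexes of $A$-modules, because $\oX$ is proper over $k$ and $A$ is regular. By Lemma \ref{model},
$$\wU=\Cone\big(\bP[z]\x{1-zj}\bQ[z]\big),\qquad V=\Cone(\bP\to\bQ).$$
Hence $\wU$ is perfect and specializes to $V$ at $z=0$. Both $\det\wU$ and $(\det V)[z]$ are identified with $(\det\bQ\otimes(\det\bP)^{-1})[z]$, and this gives $\gamma$. It is unique because $A[z]^\times=k^\times$. In particular it does not depend on the model. This proves (1).

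At $z=0$ the map $\lambda$ is the projection onto $\Lie(\sS)$, so $\wrho$ is the identity modulo $z$. By Nakayama's lemma it is a quasi-isomorphism over $T_{(z)}$. Therefore $\det(\wrho)\circ\gamma$ is multiplication by some $\Phi(z)\in T_{(z)}^\times\subset K_\infty[[z]]$. Fix $n\geq2$. To prove (2) we show that $\Phi(z)\equiv L(\sS,z)\bmod z^n$.

Define polynomials in $K[\theta]$ by
$$h=\prod_{r=1}^{n-1}\frac{(t-\theta^{q^r})(\theta-\theta^{q^r})}{(t-t^{q^r})^2},\qquad h_s=\frac h{\prod_{r=1}^s(t-\theta^{q^r})}\quad(0\leq s<n).$$
They have two properties.
\begin{enumerate}
\item[(a)] $h_s\equiv\ell_s^{-1}\bmod(t-\theta)$. In particular $h\equiv1\bmod(t-\theta)$.
\item[(b)] $h_s$ vanishes in $k_x\otimes K$ for every $x\in X_0$ with $\deg x<n$.
\end{enumerate}
A subscript $K$ will denote $\otimes_AK$. By (a), $(1-h)Q_K\subset P_K$. So we may define
$$g_Q=1+\sum_{s=1}^{n-1}z^sh_sj'^s\ \text{ on }Q_K[z],\qquad g_P=1-z(1-h)j\ \text{ on }P_K[z].$$
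Replace the model by $\sI^NQ^\circ$ with $(q-1)N\geq\deg h$, which does not change $\Phi$. The polynomials $1-h$ and $h_s$ have poles of order at most $\deg h$ along $D$. Hence for the new model
\begin{equation}\label{vanish}
h_sj'^s(Q_K^\circ)\subset\sI Q_K^\circ\quad(s\geq1),\qquad(1-h)j(P_K^\circ)\subset\sI P_K^\circ.
\end{equation}

For $p\in P_K$ and $1\leq s<n$, (\ref{rel}) gives $h_sj'^sp=h_{s-1}j'^{s-1}jp$. The terms of $g_Q(p-zjp)$ therefore cancel in pairs, leaving
$$g_Q(p-zjp)\equiv p-zjp+zhjp=g_P(p)\pmod{z^n}.$$
By (a), $g_Q(y)$ modulo $P_K$ is the truncation of the series $\lambda(y)$. Put $K_n=K[z]/(z^n)$. We obtain a commutative diagram of complexes of $K_n$-modules,
$$\begin{CD}
\check C(P^\circ)\otimes_AK_n@>{1-zj}>>\check C(Q^\circ)\otimes_AK_n@>>>\wU\otimes_{A[z]}K_n\\
@V{g_P}VV@V{g_Q}VV@VVV\\
\check C(P^\circ)\otimes_AK_n@>{i}>>\check C(Q^\circ)\otimes_AK_n@>>>V\otimes_AK_n.
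\end{CD}$$
Here the complexes on the right are represented by the cokernels, so that the rows are short exact sequences. The vertical maps are the identity modulo $z$, hence are isomorphisms. The right one becomes $\wrho\bmod z^n$ after extension of scalars to $K_\infty$. The two rows are those which define $\gamma$. By the multiplicativity of determinants,
\begin{equation}\label{ratio}
\Phi(z)\equiv\frac{\det(g_Q\mid\bQ_K)}{\det(g_P\mid\bP_K)}\pmod{z^n}.
\end{equation}

We compute both determinants by Lemma \ref{trace} on $\oX$. Points of degree at least $n$ contribute $1$ modulo $z^n$. Points of $D$ contribute $1$ by (\ref{vanish}). Let $x\in X_0$ have degree less than $n$. By (b), $g_Q$ acts as the identity on $Q_x$, and $g_P$ acts as $1-z\,i_x^{-1}j_x$ on $P_x$. So
$$\det(g_Q\mid\bQ_K)\equiv1,\qquad\det(g_P\mid\bP_K)\equiv L(\sS,z)^{-1}\pmod{z^n}.$$
With (\ref{ratio}), this proves (2).

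By (2), the cone of $\wrho$ has torsion cohomology over the principal ideal domain $T$. Over the discrete valuation ring $T_{(z-1)}$, the valuation of $\det\wrho$ is the alternating sum of the lengths of the cohomology modules of this cone. This gives the formula for $e$. Dividing the identity of (2) by $(1-z)^e$ and putting $z=1$ gives the formula for $\rho^*$. If $\rho$ is a quasi-isomorphism, then so is $\wrho$ over $T_{(z-1)}$, by Nakayama's lemma. In that case $e=0$ and $\rho^*=\det\rho$.

Finally, the determinant of a perfect complex over $A$ is the alternating product of the determinants of its cohomology modules. For a finitely generated $A$-module $M$, the image of $\det M$ in $\det(M\otimes_AK)$ is $|M_\tors|^{-1}\det(M/\tors)$. So the equality $\det(\rho)(\det U(\sS))=L(\sS,1)\det V$ takes the form (\ref{formula}). This proves (3). \qed

\begin{proof}[Proof of Corollary \ref{curve}]
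Let $\oX$ be the smooth projective curve containing $\Spec R$. Then $Q^\circ_K$ is a vector bundle on the curve $\oX\times\Spec K$, and $H^0(\oX,Q^\circ)$ is torsion free over $A$. After replacing $Q^\circ$ by $\sI^NQ^\circ$ with $N$ large, we get $H^0(\oX,Q^\circ)=H^0(\oX,P^\circ)=0$. So $\bP$ and $\bQ$ are concentrated in degree $1$, and $U^m=0$ for $m\neq0,1$. The complex $V$ is concentrated in degree $0$. The cone of $\wrho$ is thus represented by a map of finite free $T$-modules
$$H^1(\bP)\otimes_AT\to\big(H^1(\bQ)\oplus V^0\big)\otimes_AT.$$
By Theorem \ref{shtuka} (2), this is a square matrix whose determinant is $L(\sS,z)$ up to a unit of $T$. Hence $L(\sS,z)\in T$, and $L(\sS,1)\neq0$ exactly when $\rho$ is a quasi-isomorphism. Now apply Theorem \ref{shtuka} (3).
\end{proof}

\section{Proof of Theorem \ref{main}}

\noindent We begin with two lemmas on additive groups. As usual $\tau$ is the $q$-Frobenius of $\G_a$. For an additive group $G$ over a $k$-scheme $Y$, let $\sN={\mathcal H}om_k(\G_a,G)$. This is a locally free right $\sO_Y\{\tau\}$-module. It is quasi-coherent as a right $\sO_Y$-module, and $\sN/\sN\tau=\Lie(G)$.

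\begin{lem}\label{present}
Let $Y$ be a $k$-scheme of finite type. Let $G$ be an additive group over $Y$ with an action of $\Lambda$, where $\Lambda$ is $k$ or $A$. There are coherent $\sO_Y\otimes\Lambda$-modules $P\subset Q\subset\sN$ and a $q$-linear map $j:P\to Q$ such that $Q/P=\Lie(G)$ and
\begin{equation}\label{res}
0\to P\otimes_{\sO_Y}\sO_Y\{\tau\}\x{p\otimes1\,\mapsto\,p\otimes1-jp\otimes\tau}Q\otimes_{\sO_Y}\sO_Y\{\tau\}\to\sN\to0
\end{equation}
is exact. One can require $Q$ to contain finitely many given local sections of $\sN$.
\end{lem}

\begin{proof}
Choose a coherent $\sO_Y\otimes\Lambda$-submodule $Q_0\subset\sN$ which contains the given sections and generates $\sN$ over $\sO_Y\{\tau\}$. The submodules $Q_m=\sum_{s\leq m}Q_0\tau^s$ are coherent, as Frobenius is finite, and their union is $\sN$. The coherent module $Q_0\cap\sN\tau$ lies in $Q_m\tau$ for some $m\geq1$. Put $Q=Q_m$ and $P=Q\cap\sN\tau$. Then $Q/P=\Lie(G)$, and
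$$P=(Q_0\cap\sN\tau)+Q_{m-1}\tau\subset Q\tau.$$
Right multiplication by $\tau$ is injective on $\sN$, so we can define $j$ by $(jp)\tau=p$. It is $q$-linear.

The first map of (\ref{res}) is injective, as one sees from the term of lowest degree in $\tau$. The second map is surjective, and the composite is zero. Let $y=\sum_{s\leq l}y_s\otimes\tau^s$ map to $0$ in $\sN$. If $l=0$ then $y=0$. Otherwise $y_0\in P$, and subtracting the image of $y_0\otimes1$ from $y$ leaves $y'\tau$. Here $y'$ has degree less than $l$ and maps to $0$. We conclude by induction on $l$.
\end{proof}

Since $\sN$ is locally free, (\ref{res}) is locally split. Let $\Spec B$ be an affine open on which $G\simeq\G_a^d$. For every left $B\{\tau\}$-module $M$ we get an exact sequence
\begin{equation}\label{resM}
0\to P(B)\otimes_BM\x{1-j\otimes\tau}Q(B)\otimes_BM\to M^d\to0.
\end{equation}
Taking $M=B$ gives an exact sequence of sheaves
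\begin{equation}\label{resG}
0\to P\x{1-j}Q\x{\varepsilon}G\to0,\qquad\varepsilon(y)=y(1).
\end{equation}
With $\Lambda=k$, this shows that \emph{the groups $H^m(Y,G)$ are finite if $Y$ is proper over $k$}. With $\Lambda=A$, it attaches a shtuka $\sS=(P,Q,j)$ to every Anderson module $E$, and $\Lie(\sS)=\Lie(E)$.

\begin{lem}\label{extend}
Let $Z$ be a separated $k$-scheme of finite type, let $X\subset Z$ be open, and let $G$ be an additive group over $X$. There is a proper morphism $Z'\to Z$, which is an isomorphism over $X$, such that $Z'-X$ is the support of an effective Cartier divisor $D'$ and $G$ extends to an additive group $G'$ over $Z'$.

If $Z$ is an $A$-scheme and $G$ is an Anderson module, then $G'$ can be chosen to be an Anderson module whose restriction to $D'$ is isomorphic to that of $\Lie(G')$ as an $A$-module scheme.
\end{lem}

\begin{proof}
Cover $X$ by finitely many opens $X_\alpha$ on which $G\simeq\G_a^d$. Let $\sJ_\alpha$ be an ideal defining $Z-X_\alpha$, and blow up $\sum_\alpha\sJ_\alpha$. The pullback of this ideal defines an effective Cartier divisor $D'$ with complement $X$. The opens on which it is generated by $\sJ_\alpha$ cover the blow-up, and they meet $X$ in the $X_\alpha$.

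Choose a coherent extension $\sL$ of $\Lie(G)$ inside its direct image. In the case of an Anderson module, $\sO\otimes A$ acts on this direct image through a quotient which is finite over $\sO$. So we may take $\sL$ stable under $A$. By \cite[Premi\`ere partie, 5.2.2]{RG}, after a further blow-up with centre in $D'$, the strict transform of $\sL$ is locally free. It inherits the action of $A$. Call the resulting scheme $Z'$, and keep the names $D'$ and $\sL$.

Cover $Z'$ by finitely many affine opens $W$ on which $\sL$ is free and $D'$ has an equation $f_W$, and such that $G\simeq\G_a^d$ on $W\cap X$. Choose coordinates on $G|_{W\cap X}$ which induce a basis of $\sL|_W$. The transition maps, and the $\varphi_a$ for $a$ in a finite set of generators of $A$, are matrices $\sum_sg_s\tau^s$. Here $g_0$ is regular, and the other $g_s$ have poles only along $D'$.

Divide the coordinates on each $W$ by $f_W^N$. This multiplies $g_s$ by $f_W^{N(q^s-1)}$ times a unit. For $N$ large, all $g_s$ with $s\geq1$ become regular and vanish on $D'$. The cocycle relations, the relations in $A$ and the nilpotence condition extend from $X$, which is schematically dense. Gluing gives $G'$. On $D'$ the transition maps and the action of $A$ are linear, which proves the last assertion.
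\end{proof}

\begin{proof}[Proof of Lemma \ref{euler}]
Let $\sS$ be a shtuka attached to $E$ by Lemma \ref{present}. Apply (\ref{resM}) to $M=k_x$, first with $\tau=0$ and then with $\tau$ the Frobenius. We see that $i$ and $i-j$ are injective maps $P\otimes_{\sO_X}k_x\to Q\otimes_{\sO_X}k_x$ of finitely generated $A$-modules. Their cokernels are $\Lie(E)(k_x)$ and $E(k_x)$. Hence
$$|E(k_x)|=f_x(1)\cdot|\Lie(E)(k_x)|.$$

We bound the zeros of $f_x(z)$ as in \cite{CGL}. Fix a nonconstant $t\in A$. On a finite trivializing covering of $X$ write $\varphi_t=\sum_{s=0}^rA_s\tau^s$, with $r\geq1$. Let $\zeta\in\overline K_\infty$ be a zero of $f_x(z)$. Then $i_x-\zeta j_x$ has a nonzero cokernel. Apply (\ref{resM}) to $M=k_x\otimes\overline K_\infty$, with $\tau$ acting as $\zeta$ times the Frobenius of $k_x$. It shows that $t\in\overline K_\infty$ is an eigenvalue of $\sum_s\zeta^s(A_s\tau^s)$ on $k_x^d\otimes\overline K_\infty$, where each $A_s\tau^s$ is a $k$-linear endomorphism of $k_x^d$. So $|t|_\infty\leq\max(1,|\zeta|_\infty)^r$, that is, $|\zeta|_\infty\geq|t|_\infty^{1/r}$.

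It follows that the coefficient of $z^m$ in $f_x(z)$ has absolute value at most $|t|_\infty^{-m/r}$. As $f_x(z)\equiv1\bmod z^{\deg x}$, the product $L(\sS,z)$ converges in $T^\times$. Moreover $f_x=f_x(1)$ lies in $1+\mathfrak m_\infty$. It is unique since $A^\times=k^\times$. Finally,
\begin{equation}\label{sameL}
L(E/X)=L(\sS,1).\qedhere
\end{equation}
\end{proof}

From now on $X$ is proper over $A$. Choose $t$ such that $\partial\varphi_t=\theta$. By Lemma \ref{extend} there is a compactification $\oX$ over which $E$ extends to an additive group $\oE$. Choose the covering by charts so that $\oE$ is trivial on each of them. Let $e_1,\dots,e_d\in\sN(W\cap X)$ be the coordinate maps $\G_a\to E$ of a chart $W$. On an intersection we use the coordinates of its first member. Choose $\sS$ by Lemma \ref{present} so that $Q$ contains all the $e_a$, and choose a model $Q^\circ$. For $b\in B^d$ write $eb=\sum_ae_ab_a\in Q(B)$. Then $\varepsilon(eb)=b$ and $[eb]=b$.

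On a chart meeting $D$, we give $\wB$ the $u$-adic norm, with unit ball $\wB^\circ$. Put
$$\Omega_N=(u^NB^\circ)^d,\qquad\wO_N=(u^N\wB^\circ)^d.$$
We recall the construction of the exponential from \cite{A}. Write $\varphi_t=\sum_{m=0}^rA_m\tau^m$. The equation $\exp_E\circ\,\theta=\varphi_t\circ\exp_E$ for $\exp_E=\sum_sc_s\tau^s$ with $c_0=1$ reads
$$(\theta^{q^s}-\theta)c_s=\sum_{m=1}^{\min(r,s)}A_mc_{s-m}^{(q^m)}.$$
It has a unique solution over $\wB$. By uniqueness, $\exp_E$ is $A$-linear and independent of the coordinates. The numbers $v_s=q^{-s}\log\|c_s\|$ satisfy
$$v_s\leq\max_{1\leq m\leq r}v_{s-m}-\log\|\theta\|+O(q^{-s}).$$
So $v_s\to-\infty$ and $\exp_E$ is entire. Near $0$ we have $\|\exp_Eb-b\|=O(\|b\|^q)$. Hence for $N$ large, $\exp_E$ is an automorphism of $\wO_N$ which is the identity modulo $\wO_{N+1}$. Let $\log$ be its inverse.

As $B$ is dense in $\wB$, the map $E(B)\oplus\Lie(\wB)\to E(\wB)$ defining $U(E/X)$ is surjective. Therefore $U(E/X)\simeq\check C(\fE)$, where
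$$\fE(W)=\{(x,\xi)\in E(B)\oplus\Lie(\wB)\mid x=\exp_E\xi\text{ in }E(\wB)\}.$$
This is the analogue of the sheaf of units in \cite{T2,F}. Over $\Spec R$, comparisons of units with shtuka or motivic cohomology are found in \cite{T2,F,M,G2}. In the next lemma $\lambda$ is evaluated at $z=1$.

\begin{lem}\label{compare}
For each chart $W$ of the \v Cech complex, the sequence
$$0\to P^\circ(W)\x{1-j}Q^\circ(W)\x{(\varepsilon,\lambda)}\fE(W)\to0$$
is well defined and exact. If $W$ meets $D$ and $N$ is large, the projection $\fE(W)\to\Lie(\wB)/\wO_N$ is surjective, and its kernel is $\{(x,\log x)\mid x\in\Omega_N\}$.
\end{lem}

\begin{proof}
If $W$ misses $D$, this is (\ref{resG}). Suppose that $W$ meets $D$. The map $1-j$ is injective by (\ref{resG}). Let $H=Q^\circ(W)/(1-j)P^\circ(W)$. The maps $\varepsilon$ and $\lambda$ factor through $H$. We write $\equiv$ for equality in $H$.

\emph{Step 1: generators of $H$.} Let $y\in Q(B)$. In $\sN$ we can write $y=\sum_s(e\beta_s)\tau^s$ with $\beta_s\in B^d$. By (\ref{res}), the element $y\otimes1-\sum_se\beta_s\otimes\tau^s$ is the image of some $\sum_sp_s\otimes\tau^s$ with $p_s\in P(B)$. Applying this identity to $b\in B$ gives
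$$yb-e\,y(b)=(1-j)\sum_sp_sb^{q^s},\qquad\text{where }y(b)=\sum_s\beta_sb^{q^s}.$$
Hence, for any $N$, there is $N'$ depending on $y$ and $N$ such that
\begin{equation}\label{small}
yb\equiv e\,y(b)\quad\text{and}\quad y(b)\in\Omega_N\qquad\text{for all }b\in u^{N'}B^\circ.
\end{equation}
Apply this to the elements $y=te_a$. For all large $N$ we then have $e\Omega_N\subset Q^\circ(W)$ and
\begin{equation}\label{tact}
t\cdot eb\equiv e\,\varphi_t(b),\quad\varphi_t(b)\in\Omega_N\qquad\text{for all }b\in\Omega_{N+1}.
\end{equation}
Fix such an $N$, large enough for $\log$ to be defined on $\wO_N$ as above. By Lemma \ref{model} (3), $u^{N'}Q^\circ(W)$ surjects onto $H$ for every $N'$. Apply (\ref{small}) to finitely many generators of $Q^\circ(W)$ over $B^\circ[t]$. It follows that $e\Omega_N$ generates $H$ over $k[t]$.

\emph{Step 2: $\lambda(eb)=\log b$ for $b\in\Omega_N$.} Since $j'^s$ is $q^s$-linear, Lemma \ref{lambda} shows that $b\mapsto\lambda(eb)$ is a $k$-linear power series with linear term $b$ which converges on $\wO_N$. So $\nu(b)=\lambda(eb)-\log b$ is continuous on $\wO_N$, and $\|\nu(b)\|=O(\|b\|^q)$. By (\ref{tact}) and continuity, $\nu(\varphi_tb)=\theta\nu(b)$ on $\wO_{N+1}$. For $b\in\wO_N$ put $b_m=\exp_E(u^m\log b)\in\wO_{N+m}$. Then $\varphi_tb_{m+1}=b_m$, so $\nu(b)=\theta^m\nu(b_m)$. This tends to $0$ as $m\to\infty$, and hence $\nu=0$.

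The $k[t]$-linear maps $\varepsilon$ and $\exp_E\circ\lambda$ from $H$ to $E(\wB)$ thus agree on $e\Omega_N$. By Step 1 they are equal. So $(\varepsilon,\lambda)$ maps $H$ to $\fE(W)$.

\emph{Step 3: bijectivity.} For $m\geq0$ put
$$H_m=\sum_{a\leq m}t^ae\Omega_N\subset H,\qquad\fE_m=\{(x,\xi)\in\fE(W)\mid\xi\in\wO_{N-m}\}.$$
These filtrations are exhaustive, and $H_m$ maps to $\fE_m$. Since $B/u^NB^\circ=\wB/u^N\wB^\circ$, we have $\fE_0=\{(x,\log x)\mid x\in\Omega_N\}$. The composite $\Omega_N\twoheadrightarrow H_0\to\fE_0$ is bijective, so $H_0\simeq\fE_0$. For $m\geq1$, (\ref{tact}) shows that $b\mapsto t^meb$ induces the first of the maps
$$\Omega_N/\Omega_{N+1}\twoheadrightarrow H_m/H_{m-1}\to\fE_m/\fE_{m-1}\hookrightarrow\wO_{N-m}/\wO_{N-m+1}.$$
By Step 2 the composite is multiplication by $\theta^m$, which is bijective. So all three maps are bijective. This proves that $H\simeq\fE(W)$, and also the last assertion of the lemma.
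\end{proof}

The maps $\varepsilon$ and $\lambda$ are $A$-linear and do not depend on coordinates. By Lemmas \ref{model} (4) and \ref{compare},
\begin{equation}\label{sameU}
U(E/X)\simeq U(\sS),
\end{equation}
compatibly with the regulators. In particular the $U^m$ are finitely generated, and almost all of them vanish.

It remains to show that $\rho$ is a quasi-isomorphism. Take $N$ large enough for all charts. Let $\oE_N\subset\oE$ be the sheaf of sections vanishing on the divisor $ND$. Its sections on a chart meeting $D$ form $\Omega_N$. The sequence $0\to\oE_N\to\oE\to\oE|_{ND}\to0$ is exact, and $\oX$ and $ND$ are proper over $k$. So the groups $H^m(\oX,\oE_N)$ are finite, by the remark after (\ref{resG}).

The $\wO_N$ are the sections of the completion of $\sI^N\Lie(\oE)$ along $D$, and we take them to be zero on charts missing $D$. By Lemma \ref{compare} there is an exact sequence
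$$0\to\check C(\oE_N)\to\check C(\fE)\oplus\check C(\wO_N)\to\check C(\Lie(\wB))\to0.$$
Hence each map
$$U^m\oplus H^m(\check C(\wO_N))\to V^m\otimes_AK_\infty$$
has finite kernel and cokernel. By the theorem on formal functions, $H^m(\check C(\wO_N))$ is a finitely generated $k[[u]]$-module which becomes $V^m\otimes_AK_\infty$ after inverting $u$. Its image is therefore a compact open subgroup. This subgroup has finite preimage in $U^m$, and its sum with $\rho(U^m)$ has finite index. So $U^m\to V^m\otimes_AK_\infty$ has finite kernel, and its image is discrete and cocompact. A discrete cocompact $A$-submodule of a finite dimensional $K_\infty$-vector space is a lattice. Thus $U^m\otimes_AK_\infty\simeq V^m\otimes_AK_\infty$.

Formula (\ref{formula}) now follows from Theorem \ref{shtuka} (3), (\ref{sameL}) and (\ref{sameU}). \qed

\begin{proof}[Proof of Example \ref{legendre}]
Here $\theta=t$ and $E=C$. We have $H^0(X,\sO_X)=A$ and $H^1(X,\sO_X)=A\eta$, where Frobenius sends $\eta$ to $b\eta$. So $H^0(X,C)$ and $H^1(X,C)$ are the modules of $A$-points of the Drinfeld modules $t+\tau$ and $t+b\tau$. On the cohomology of $X^\an$, the map $\exp_C$ induces their exponentials.

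The coefficient of $\tau^s$ in the second exponential has degree $\frac{q^s-1}{q-1}\deg b-sq^s$. This is negative for $s\geq1$, since $\deg b<q$. The same holds for the first exponential. So both are isometries of the closed unit ball of $K_\infty$ onto itself. It follows that both class modules vanish and that both lattices of units are generated by the logarithm of $1$.

The long exact sequence of $U(C/X)$ identifies $U^0$ and $U^1$ with these two lattices, and the other $U^m$ vanish. The two logarithms are the sums in the statement, and they lie in $1+\mathfrak m_\infty$. Now apply (\ref{formula}).
\end{proof}

\section{Proof of Theorem \ref{open}}

\noindent By Nagata's theorem, $X$ is open in a proper $A$-scheme $Z$. For an Anderson module $E$, take for $(X',E')$ the pair given by Lemma \ref{extend}. At a closed point $x\notin X$ we have $E'(k_x)\simeq\Lie(E')(k_x)$ as $A$-modules, so $f_x=1$.

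Now let $\sS=(P,Q,j)$ be a shtuka. Let $X'$ be the blow-up of $Z$ along $Z-X$. Then $X$ is the complement of an effective Cartier divisor, with ideal $\sJ$ say. Let $\iota:X\to X'$ be the inclusion. Choose a coherent extension $Q'\subset\iota_*Q$ of $Q$, and put $P'=Q'\cap\iota_*P$. The quotient $Q'/P'\subset\iota_*(Q/P)$ is killed by a power of the ideal of the graph.

We have $j(P')\subset\sJ^{-c}Q'$ for some $c$, and hence $j(\sJ^NP')\subset\sJ^{N+1}Q'$ when $(q-1)N>c$. For such $N$, the triple $\sS'=(\sJ^NP',\sJ^NQ',j)$ is a shtuka on $X'$ extending $\sS$. At every closed point $x\notin X$ we have $j_x=0$, so $f_x(z)=1$. \qed

\end{document}
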